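\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,titlesec}
\usepackage[hidelinks]{hyperref}
\titleformat{\section}{\centering\Large\bfseries}{\thesection.}{0.3em}{}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection.}{0.3em}{}[.\hspace{0.4em}--]
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{introtheo}{Theorem}
\newtheorem*{theono}{Theorem}
\newtheorem*{conjno}{Conjecture}
\theoremstyle{definition}
\newtheorem{exple}[theo]{Example}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Kcal}{\mathscr K}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vladut}{Vl\u{a}du\c{t}}

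\title{\bf On the generalized Brauer--Siegel theorem,\\ without descent of zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{R\'esum\'e --}
Cette note donne une preuve courte du th\'eor\`eme de Brauer--Siegel g\'en\'eralis\'e de Griffon, Lebacque et R\'emond. Leur hypoth\`ese de complexit\'e galoisienne n'y intervient pas~: la preuve vaut pour toute famille asymptotiquement exacte.
\medskip

\noindent\textbf{Abstract --}
This note gives a short proof of the generalized Brauer--Siegel theorem of Griffon, Lebacque and R\'emond. Their hypothesis on Galois complexity plays no part in it, so it applies to every asymptotically exact family. An interpolation determinant, adapted from OpenAI's work on Landau--Siegel zeros, shows that every number field has many primes of degree one. Hecke's integral formula converts this into an estimate for the residue of the zeta function. The proof uses neither Siegel's theorem, nor Artin $L$-functions, nor any information on zeros of zeta functions.
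\medskip

\noindent\textit{Keywords:} Brauer--Siegel theorem, asymptotically exact families, interpolation determinants.

\noindent\textit{2020 Math.\ Subj.\ Classification:} 11R42, 11R29, 11R44.

\section*{Introduction}

The class number $h(K)$ and the regulator $R(K)$ of a number field $K$ are hard to estimate separately, but their product is governed by the discriminant $\Delta(K)$. Put $g(K)=\log\sqrt{|\Delta(K)|}$. The basic result comes from \cite{Siegel,Brauer}.

\begin{theono}[Brauer--Siegel]
Let $(K_i)$ be a sequence of number fields with $[K_i:\Q]/g(K_i)\to0$. If the $K_i$ have bounded degree, or are Galois over $\Q$, then $\log(h(K_i)R(K_i))\sim g(K_i)$.
\end{theono}

When the degree is comparable to $g(K_i)$, the archimedean places and the primes of small norm affect the limit. Tsfasman and \Vladut{} \cite{TV} measured their effect by a number $\beta(\Kcal)$, attached to any \emph{asymptotically exact} family $\Kcal$ (see \S\ref{ss:TV} for the definitions).

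\begin{conjno}[Tsfasman--\Vladut]
For every asymptotically exact family $\Kcal=(K_i)$,
\begin{equation}\label{eq:BS}\tag{BS}
\lim_{i\to\infty}\frac{\log\big(h(K_i)R(K_i)\big)}{g(K_i)}=\beta(\Kcal).
\end{equation}
\end{conjno}

They proved \eqref{eq:BS} under the generalized Riemann hypothesis. Unconditional cases, under assumptions of normality or solvability, were obtained in \cite{TV,Zykin,Lebacque,Dixit,Wong}. Griffon, Lebacque and R\'emond brought these cases together by means of the \emph{Galois complexity} $\xi_{K/\Q}$. This is the least $\xi$ such that $K$ is reached from $\Q$ by a chain of extensions, each having a Galois closure of degree at most $\xi$. Their main result \cite[Th\'eor\`eme~1]{GLR} reads as follows.

\begin{theono}[Griffon--Lebacque--R\'emond]
An asymptotically exact family $(K_i)$ satisfies \eqref{eq:BS} as soon as $\log\xi_{K_i/\Q}=o(g(K_i))$.
\end{theono}

Their proof carries an exceptional zero of $\zeta_{K_i}$ down a chain of subfields to a quadratic field, where Siegel's theorem applies. The descent relies on the Aramata--Brauer theorem and on Stark's theorem on simple zeros \cite{Stark}, hence on Artin $L$-functions and class field theory. To pass from zeros to \eqref{eq:BS}, they use Lebacque's effective Mertens theorem for number fields \cite{Lebacque} and an inequality from \cite{TV}.

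Two developments of 2026 bear on the question. First, OpenAI \cite{OAI} excluded Landau--Siegel zeros of Dirichlet $L$-functions by a determinant argument. Kerr \cite{Kerr} simplified it, and Banks \cite{Banks} combined it with Stark's descent to obtain an effective Brauer--Siegel theorem for the Galois extensions of a fixed field. Second, preprints of Cureton--Thorner \cite{CT} and Liu \cite{Liu} announce, by much deeper methods, a zero-free half-plane common to all Dedekind zeta functions. Together with \cite[Lemme~2.2]{GLR}, this would give the whole conjecture. The contribution of this note is therefore a short proof of the next statement, independent of all the results just quoted.

\begin{introtheo}\label{th:main}
Every asymptotically exact family of number fields satisfies \eqref{eq:BS}.
\end{introtheo}

This contains the theorem of Griffon, Lebacque and R\'emond. We work with primes instead of zeros, and no subfield of $K$ is examined. Let $\Phi_p(K)$ be the number of prime ideals of $K$ of norm $p$. The main step is the following inequality.

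\begin{introtheo}\label{th:primes}
There is an effective absolute constant $c_0$ such that, for every number field $K\ne\Q$ and every $X\ge1$,
\[
\sum_{p\le X}\Phi_p(K)\,\frac{\log p}{p}\ \ge\ \frac14\log X-c_0\,[K:\Q]\,g(K).
\]
\end{introtheo}

Its proof follows the method of \cite{OAI} and uses ideas from \cite{Kerr,Banks}; the debts are detailed in \S\ref{ss:comments}. The added observation is that the method needs no normality, and that the degree of the Galois closure cancels from the estimates. Beyond basic algebraic number theory and convexity, the results used without proof are Minkowski's theorems, the estimates of Chebyshev and Mertens for rational primes, the class number formula, and Hecke's integral formula for $\zeta_K$.

\section{Definitions and notation}

\subsection{Genus and small integers}\label{ss:small}
Throughout, $K\neq\Q$ is a number field of degree $n$, signature $(r_1,r_2)$ and \emph{genus} $g=g(K)$, and $p$ is a prime number. Constants implied by $O(\cdot)$ are absolute and effective. Minkowski's discriminant bound gives $n=O(g)$. We recall that, for $x\ge1$,
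\begin{equation}\label{eq:mertens}
\sum_{p\le x}\log p=O(x),\qquad \sum_{p\le x}\frac{\log p}{p}=\log x+O(1).
\end{equation}

The \emph{house} of an algebraic number is the largest modulus of its conjugates. The lattice $\OO_K\subset\R^{r_1}\times\CC^{r_2}$ has covolume $2^{-r_2}e^g$, and the unit ball of the maximum norm has volume $2^{r_1}\pi^{r_2}$. By Minkowski's second theorem, the product of the successive minima is at most $(2/\pi)^{r_2}e^g\le e^g$. Each minimum is at least $1$, since a nonzero algebraic integer has house at least $1$. Hence \emph{$K$ has a $\Q$-basis of algebraic integers of house at most $e^g$}.

\subsection{Tsfasman--\Vladut{} invariants}\label{ss:TV}
For a prime power $q$, let $\Phi_q(K)\le n$ count the prime ideals of norm $q$. Put also $\Phi_\R(K)=r_1$ and $\Phi_\CC(K)=r_2$. A sequence $\Kcal=(K_i)$ of number fields other than $\Q$ is an \emph{asymptotically exact family} if $g(K_i)\to\infty$ and the limit $\phi_\alpha=\lim_i\Phi_\alpha(K_i)/g(K_i)$ exists whenever $\alpha$ is $\R$, $\CC$ or a prime power. One then sets
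\[
\beta_0(\Kcal)=\sum_q\phi_q\log\frac q{q-1},\qquad
\beta(\Kcal)=1+\beta_0(\Kcal)-\phi_\R\log2-\phi_\CC\log2\pi .
\]
The convergence of the series will come out of the proof.

\subsection{Architecture of the proof}
By the class number formula, the residue of $\zeta_K$ at $1$ is
\[
\zeta_K^*(1)=\frac{2^{r_1}(2\pi)^{r_2}h(K)R(K)}{w\,e^{g}},
\]
where $w$ counts the roots of unity in $K$. Since $\varphi(w)\le n$, we have $w\le2n^2=O(g^2)$. So \eqref{eq:BS} is equivalent to
\begin{equation}\label{eq:goal}
\lim_{i\to\infty}\frac{\log\zeta^*_{K_i}(1)}{g(K_i)}=\beta_0(\Kcal).
\end{equation}
Section~\ref{s:hecke} reduces \eqref{eq:goal} to a lower bound for $-\zeta_K'/\zeta_K$ at one real point to the right of $1$. Section~\ref{s:primes} proves Theorem~\ref{th:primes}, and Section~\ref{s:proof} deduces that bound from it.

\section{Hecke's formula and the Brauer--Siegel theorem}\label{s:hecke}

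Put
\[
G(s)=e^{gs}\big(\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2},
\qquad \Lambda=G\,\zeta_K,\qquad \lambda=G(1)\,\zeta_K^*(1).
\]
Hecke's proof of the functional equation gives, after summing over the ideal classes,
\begin{equation}\label{eq:hecke}
\Lambda(s)=\frac{\lambda}{s-1}-\frac\lambda s+J(s),\qquad
J(s)=\int_1^\infty(t^s+t^{1-s})\,f(t)\,\frac{dt}t
\end{equation}
(see \cite[XIII, \S\S2--3]{Lang} or \cite[VII, \S5]{Neukirch}). Here $f$ is a sum of integrals of theta series without their constant terms. All we need is that $f\ge0$ and that $f$ decays faster than any power of $t$.

\begin{lemm}\label{le:residue}
There is an effective absolute constant $c>0$ such that, for $0<\eps\le1$,
\[
\eps^2e^{-c\eps g}\Big(-\frac{\zeta_K'}{\zeta_K}(1+\eps)-cg\Big)
\ \le\ \frac{\zeta_K^*(1)}{\zeta_K(1+\eps)}\ \le\ 2e^{c\eps g}.
\]
\end{lemm}

\begin{proof}
The function $J$ is nonnegative and nondecreasing on $[1/2,\infty)$. At $s=1+\eps$, formula \eqref{eq:hecke} and its derivative therefore give $\Lambda(s)\ge\lambda/2$ and $\Lambda'(s)\ge-\lambda/\eps^2$. In other words,
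\begin{equation}\label{eq:two}
-\eps^2\,\frac{\Lambda'}{\Lambda}(s)\ \le\ \frac{\lambda}{\Lambda(s)}
=\frac{G(1)}{G(s)}\cdot\frac{\zeta_K^*(1)}{\zeta_K(s)}\ \le\ 2 .
\end{equation}
On $[1,2]$ we have $|G'/G|\le g+O(n)\le cg$ for a suitable $c$. Thus $-\Lambda'/\Lambda\ge-\zeta_K'/\zeta_K-cg$ at $s$, and $G(s)/G(1)$ lies between $e^{-c\eps g}$ and $e^{c\eps g}$. The lemma follows, its lower bound being trivial when the bracket is negative.
\end{proof}

\begin{lemm}\label{le:criterion}
Let $\Kcal=(K_i)$ be asymptotically exact, and write $g_i=g(K_i)$. If
\[
-\frac{\zeta_{K_i}'}{\zeta_{K_i}}\big(1+g_i^{-3}\big)\ge cg_i+1
\]
for all large $i$, then $\Kcal$ satisfies \eqref{eq:BS}.
\end{lemm}

\begin{proof}
Fix $\eps\in(0,1]$. Apply the upper bound of Lemma~\ref{le:residue} at $\eps$ and the lower bound at $g_i^{-3}$. For large $i$ we have $\zeta_{K_i}(1+g_i^{-3})\ge\zeta_{K_i}(1+\eps)$, so
\[
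\log\zeta_{K_i}(1+\eps)-6\log g_i-c\ \le\ \log\zeta_{K_i}^*(1)\ \le\ \log\zeta_{K_i}(1+\eps)+c\eps g_i+\log2 .
\]
Since $\Phi_q(K_i)/g_i=O(1)$, the Euler product and dominated convergence give
\[
\frac{\log\zeta_{K_i}(1+\eps)}{g_i}\longrightarrow b(\eps):=\sum_q\phi_q\log\frac1{1-q^{-1-\eps}}<\infty .
\]
The lower and upper limits of $g_i^{-1}\log\zeta^*_{K_i}(1)$ are therefore finite, and both lie in the interval $[b(\eps),b(\eps)+c\eps]$. As $\eps$ decreases to $0$, monotone convergence gives $b(\eps)\to\beta_0(\Kcal)$. Hence $\beta_0(\Kcal)$ is finite and \eqref{eq:goal} holds.
\end{proof}

\section{A theorem on primes of degree one}\label{s:primes}

We shall compare the size of a determinant with its divisibility by primes of degree at least two. The first two lemmas serve only to make this determinant nonzero.

\subsection{Translates of a finite set}
We begin with a fact from convex geometry.

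\begin{lemm}\label{le:convex}
Let $d,m\ge1$ be integers. Let $S\subset\{0,\dots,m\}^d$ and $Z\subset\Z^d\setminus\{0,\dots,(d+1)m\}^d$ be nonempty. There is $y\in\Z^d$ such that
\[
S'=\{s\in S:\ y+s\in Z\}
\]
is nonempty and lies in an affine hyperplane defined over $\Q$.
\end{lemm}

\begin{proof}
Let $C$ be the convex hull of $S$. By Carath\'eodory's theorem, each point of $C$ is a convex combination of at most $d+1$ points of $S$, and one coefficient is then at least $1/(d+1)$. So the dilates of $C$ satisfy
\[
(d+1)C=dC+C=dC+S .
\]
This compact set does not meet the closed set $Z$. Choose $z\in Z$, $u\in dC$ and $s_0\in S$ so that the nonzero vector $\eta=z-u-s_0$ has the least possible Euclidean length. Put $y=z-s_0=u+\eta$; then $s_0\in S'$.

Let $s,s'\in S'$ and $0<t\le1$. We have $y+s\in Z$ and $u+s+t(s'-s)\in dC+C$, so $|\eta-t(s'-s)|\ge|\eta|$ by minimality. Letting $t\to0$ gives $\langle\eta,s'-s\rangle\le0$, and equality follows on exchanging $s$ and $s'$. The integer vectors $s'-s$ thus span a proper subspace of $\R^d$, hence of $\Q^d$.
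\end{proof}

\subsection{Polynomials that omit one embedding}
A nonzero polynomial of degree at most $X$ in $d$ variables cannot vanish on all of $\{0,\dots,X\}^d$. For the polynomials below, a much smaller box is enough.

\begin{lemm}\label{le:zero}
Let $L$ be a number field of degree $d\ge2$, with complex embeddings $\sigma_0,\dots,\sigma_{d-1}$ and a $\Q$-basis $\omega_1,\dots,\omega_d$. Let $X\ge1$ be an integer and let $P\in\CC[x_1,\dots,x_{d-1}]$ be nonzero of total degree at most $X$. Then $P(\sigma_1\theta,\dots,\sigma_{d-1}\theta)\ne0$ for some $\theta=\sum a_i\omega_i$ with integers $0\le a_i\le3(d+1)X^{1-1/d}$.
\end{lemm}

\begin{proof}
Identify $L$ with $\Q^d$ by means of the basis. The $\sigma_j$ extend to a basis of the linear forms on $\CC^d$. Let $v$ span the common kernel of $\sigma_1,\dots,\sigma_{d-1}$. A nonzero rational linear form can be written $\mathrm{Tr}(\alpha\,\cdot)=\sum_j\sigma_j(\alpha)\sigma_j$ with $\alpha\in L^\times$, and its value at $v$ is $\sigma_0(\alpha)\sigma_0(v)\neq0$. So \emph{every rational hyperplane is transverse to $v$}.

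Let $V_T$ be the space of polynomials of degree at most $T$ in $\sigma_1,\dots,\sigma_{d-1}$. Equivalently, $V_T$ consists of the polynomial functions of degree at most $T$ on $\CC^d$ that are invariant under translation by $\CC v$. We view $P$ as a nonzero element of $V_X$.

Put $m=\lfloor3X^{1-1/d}\rfloor$ and suppose that $P$ vanishes on $\{0,\dots,(d+1)m\}^d$. It does not vanish on all of $\{0,\dots,X\}^d$, so $(d+1)m<X$ and the set $Z=\{a\in\Z^d:P(a)\ne0\}$ is nonempty. Since
\[
\dim V_{2X}\le(2X+1)^{d-1}<3^dX^{d-1}<(m+1)^d,
\]
the evaluations at the points of $\{0,\dots,m\}^d$ are linearly dependent on $V_{2X}$. Thus there are a nonempty set $S\subset\{0,\dots,m\}^d$ and nonzero complex numbers $\mu_s$ with
\begin{equation}\label{eq:relation}
\sum_{s\in S}\mu_sF(s)=0\qquad\text{for all }F\in V_{2X}.
\end{equation}

Take $y$ and $S'$ from Lemma~\ref{le:convex}, and fix $b\in S'$. Let $\mathrm{pr}$ be the affine projection of $\CC^d$, parallel to $v$, onto a rational hyperplane containing $S'$. Define
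\[
Q(a)=\prod_{i=1}^d\ \prod_{\substack{0\le t\le m\\ t\ne b_i}}(a_i-t),\qquad F(a)=P(y+a)\,Q(\mathrm{pr}(a)).
\]
Both factors of $F$ are invariant under $\CC v$, and $\deg Q=dm\le X$, so $F\in V_{2X}$. The first factor vanishes on $S\setminus S'$, the second vanishes on $S'\setminus\{b\}$, and neither vanishes at $b$. This contradicts \eqref{eq:relation}.
\end{proof}

\subsection{The determinant}
We can now prove the inequality stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{th:primes}]
Put $d=2n$ and $H=2d^2|\Delta(K)|$, so that $\log H=O(g)$. For $X<H^2$ the theorem is trivial if $c_0$ is large enough. We may therefore assume that $X$ is an integer with $X\ge H^2$.

\medskip\noindent\emph{The field.}
View $K$ as a subfield of $\CC$ and let $\ell$ be a prime factor of $|\Delta(K)|+1$. As $\ell$ is unramified in $K$, the field $L=K(\sqrt\ell)$ has degree $d$. By \S\ref{ss:small}, it has a $\Q$-basis of algebraic integers of house at most $\sqrt\ell\,e^g$. Let $M\subset\CC$ be its Galois closure over $\Q$. Only primes dividing $2\ell\Delta(K)$ can ramify in $M$, so every $p>H$ is unramified.

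Number the embeddings of $L$ so that $\sigma_1$ is the inclusion and $\sigma_0$ is the nontrivial automorphism of $L/K$. Then $\sigma_2,\dots,\sigma_{d-1}$ are exactly the embeddings that are not the identity on $K$.

\medskip\noindent\emph{The exponents.}
Let
\[
I=\{k\in\N^{d-1}:\ k_1+H(k_2+\dots+k_{d-1})\le X\},\qquad \nu=|I|,
\]
where $0\in\N$. Let $A$ and $B$ be the mean values over $I$ of $k_1$ and of $k_2+\dots+k_{d-1}$. For $j\ge2$, exchanging $k_j$ with $\lfloor k_1/H\rfloor$ while keeping $k_1\bmod H$ is an involution of $I$. So the mean of $k_j$ is at most $A/H$, and $HB\le(d-2)A$. Replacing $k_1$ by $X-k_1-H(k_2+\dots+k_{d-1})$ is another involution of $I$, so $X=2A+HB\le dA$. Since $\sqrt X\ge H\ge2d^2$, we obtain
\begin{equation}\label{eq:means}
H\le \frac Xd\le A\le X,\qquad B\le\frac A{2d},\qquad \log\nu\le d\log(X+1)\le d\sqrt X\le A .
\end{equation}

\medskip\noindent\emph{Upper bound.}
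By Lemma~\ref{le:zero}, the $\nu$ functions $\theta\mapsto\prod_{j=1}^{d-1}\sigma_j(\theta)^{k_j}$, for $k\in I$, are linearly independent on the set of $\theta\in\OO_L$ of house at most
\[
Y=3d(d+1)\sqrt\ell\,e^gX^{1-1/d}.
\]
We can thus choose $\theta_1,\dots,\theta_\nu$ in this set such that
\[
D=\det\Big(\prod_{j=1}^{d-1}\sigma_j(\theta_i)^{k_j}\Big)_{k\in I,\ 1\le i\le\nu}
\]
is a nonzero element of $\OO_M$. Every conjugate of $D$ has modulus at most $\nu!\,Y^{\nu(A+B)}$. From \eqref{eq:means} and $\log Y=(1-1/d)\log X+O(g)$, we get
\begin{equation}\label{eq:upper}
\frac{\log|N_{M/\Q}D|}{\nu A\,[M:\Q]}\ \le\ 1+\Big(1+\frac1{2d}\Big)\log Y\ \le\ \Big(1-\frac1{2d}\Big)\log X+O(g).
\end{equation}

\medskip\noindent\emph{Lower bound.}
Let $H<p\le A$, and let $\mathfrak a_p$ be the product of the primes of $K$ above $p$ of residue degree at least $2$. Its norm is $p^{\,n-\Phi_p(K)}$. Let $\mathfrak P$ be a prime of $M$ dividing $\mathfrak a_p\OO_M$. The Frobenius automorphism of $\mathfrak P$ over $\Q$ is not the identity on $K$, because the residue field of $\mathfrak P\cap\OO_K$ is larger than $\mathbb F_p$. Its restriction to $L$ is therefore $\sigma_j$ for some $j\ge2$, and
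\begin{equation}\label{eq:frob}
\sigma_1(\theta)^p\equiv\sigma_j(\theta)\pmod{\mathfrak P}\qquad\text{for all }\theta\in\OO_L .
\end{equation}

Row $k$ of our matrix lists the values of the monomial $x^k=x_1^{k_1}\cdots x_{d-1}^{k_{d-1}}$ at the points $(\sigma_1\theta_i,\dots,\sigma_{d-1}\theta_i)$. With $u=\lfloor k_1/p\rfloor$, replace this monomial by
\[
(x_1^p-x_j)^u\,x_1^{k_1-pu}\,x_2^{k_2}\cdots x_{d-1}^{k_{d-1}} .
\]
Apart from $x^k$, the monomials in the expansion arise by lowering $k_1$ by $tp$ and raising $k_j$ by $t$, with $1\le t\le u$. Their exponents lie in $I$ because $p>H$. When the rows are ordered by $k_1$, these replacements form a unitriangular transformation, so they leave $D$ unchanged. By \eqref{eq:frob}, the new row $k$ has its entries in $\mathfrak P^u$. Hence $D\in\mathfrak P^{E_p}$, where
\[
E_p=\sum_{k\in I}\Big\lfloor\frac{k_1}p\Big\rfloor\ \ge\ \nu A\Big(\frac1p-\frac1A\Big).
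\]

The exponent $E_p$ does not depend on $\mathfrak P$, and $\mathfrak a_p\OO_M$ is squarefree. So $D$ is divisible by the product of the pairwise coprime ideals $(\mathfrak a_p\OO_M)^{E_p}$. Taking norms, then using \eqref{eq:mertens} and $\log(A/H)\ge\log X-O(g)$, we find
\begin{align}
\frac{\log|N_{M/\Q}D|}{\nu A\,[M:\Q]}
&\ge\sum_{H<p\le A}\Big(1-\frac{\Phi_p(K)}n\Big)\Big(\frac1p-\frac1A\Big)\log p\notag\\
&\ge\log X-\frac1n\sum_{p\le X}\Phi_p(K)\frac{\log p}p-O(g).\label{eq:lower}
\end{align}
Compare \eqref{eq:upper} with \eqref{eq:lower} and multiply by $n$. Since $n/(2d)=1/4$, the theorem follows.
\end{proof}

\subsection{Comments}\label{ss:comments}
Omitting one embedding yields the saving $X^{1/d}$ in Lemma~\ref{le:zero}. Adjoining $\sqrt\ell$ provides an embedding that can be omitted at no cost, since a Frobenius can induce $\sigma_0$ only above a prime of $K$ of degree one. This device, the weight $H$ and the row operations all come from \cite{OAI}, where $K$ is quadratic and $L=K(\sqrt2)$. Lemmas~\ref{le:convex} and~\ref{le:zero} rearrange the nearest-point and Lagrange interpolation argument of \cite[\S3]{OAI}, in any dimension, so that it gives a non-vanishing statement. The idea of using such a statement in place of an interpolation theorem is Kerr's \cite{Kerr}, who derives it from Masser's zero estimate \cite{Masser}. Bases of small house, and the counting of $p$ by the proportion of primes above it with a suitable Frobenius, appear in \cite{Banks}.

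Banks takes his points in a Galois extension, and his constants depend on its degree. He also reports related work of Frei--Kai, Green and Kominers; the Chebotarev bound of Kominers, as stated in \cite[\S1.2]{Banks}, involves the discriminant of a Galois field. For a general $K$, applying these bounds to the Galois closure brings in a degree that can reach $n!$. Here the points stay in $L$, of degree $2n$. The closure $M$ is used only to factor $D$, and $[M:\Q]$ cancels between \eqref{eq:upper} and \eqref{eq:lower}. This is why neither a descent nor a Galois hypothesis is needed.

In Section~\ref{s:hecke}, bounding the residue from above by the positivity in \eqref{eq:hecke} is classical \cite[XVI, \S1]{Lang}. Comparing it with values of $\zeta_K$ just to the right of $1$ is the strategy of \cite[\S7]{TV}. Differentiating \eqref{eq:hecke} gives the lower bound as well, and so avoids any discussion of zeros.

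\section{Proof of the main theorem}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $\delta=g^{-3}$ and $X=e^{1/\delta}$, so that $p^{-\delta}\ge1/e$ for $p\le X$. The Dirichlet series of $-\zeta_K'/\zeta_K$ has nonnegative coefficients. Theorem~\ref{th:primes} and the bound $n=O(g)$ give
\[
-\frac{\zeta_K'}{\zeta_K}(1+\delta)\ \ge\ \frac1e\sum_{p\le X}\Phi_p(K)\frac{\log p}p\ \ge\ \frac{g^3}{4e}-O(g^2).
\]
So there is an effective absolute constant $g_0\ge1$ such that
\begin{equation}\label{eq:final}
-\frac{\zeta_K'}{\zeta_K}\big(1+g^{-3}\big)\ge cg+1\qquad\text{whenever }g\ge g_0 .
\end{equation}
The genus tends to infinity in any asymptotically exact family, so Lemma~\ref{le:criterion} applies.
\end{proof}

\section{Applications and examples}

The consequences stated in \cite{GLR} as Th\'eor\`emes~3 and~4 and Proposition~5, on towers, solvable closures and pro-$p$ extensions, are special cases of Theorem~\ref{th:main}. The descent theorem of that paper is bypassed here and is not reproved. The argument does, however, give effective bounds for individual fields. We have not tried to optimize the exponent.

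\begin{coro}
If $g\ge g_0$, then $\zeta_K^*(1)\ge e^{-c}g^{-6}$, and every zero $\rho\in(0,1)$ of $\zeta_K$ satisfies $1-\rho\ge g^{-6}$.
\end{coro}

\begin{proof}
Let $s=1+g^{-3}$. The first bound follows from Lemma~\ref{le:residue}, \eqref{eq:final} and $\zeta_K(s)\ge1$. By \eqref{eq:two} and \eqref{eq:final} we also have $\Lambda(s)\le\lambda g^6$. The function $J$ is symmetric about $1/2$ and nondecreasing on $[1/2,\infty)$. So if $\Lambda(\rho)=0$, formula \eqref{eq:hecke} gives
\[
\frac{\lambda}{\rho(1-\rho)}=J(\rho)\le J(s)\le\Lambda(s)\le\lambda g^6 .\qedhere
\]
\end{proof}

\begin{exple}
Following \cite[Remarque~4.3]{GLR}, let $K_p$ be generated by a root of $x^p-x-1$. This polynomial has Galois group $\mathfrak S_p$ \cite{Osada}, so $\xi_{K_p/\Q}=p!$, whereas $|\Delta(K_p)|\le p^p+(p-1)^{p-1}$. The hypothesis of Griffon, Lebacque and R\'emond therefore fails along every subsequence. Asymptotically exact subsequences exist by diagonal extraction, and by Theorem~\ref{th:main} they all satisfy \eqref{eq:BS}.
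\end{exple}

\begin{thebibliography}{99}\small

\bibitem{Banks} W. D. Banks, \emph{Landau--Siegel zeros over a base field and effective Brauer--Siegel}, arXiv:2610.31402 (2026).

\bibitem{Brauer} R. Brauer, \emph{On the zeta-functions of algebraic number fields}, Amer. J. Math. \textbf{69} (1947), 243--250.

\bibitem{CT} Cureton and Thorner, preprint on the quasi-Riemann hypothesis for Dedekind zeta functions (October 2026), Theorem~1.1, as quoted in \cite{Banks} and \cite{Liu}.

\bibitem{Dixit} A. B. Dixit, \emph{On the generalized Brauer--Siegel theorem for asymptotically exact families with solvable Galois closure}, arXiv:1906.11910 (2019).

\bibitem{GLR} R. Griffon, P. Lebacque and G. R\'emond, \emph{Sur le th\'eor\`eme de Brauer--Siegel g\'en\'eralis\'e}, arXiv:2105.01023.

\bibitem{Kerr} B. Kerr, \emph{A simpler proof that there are no Landau--Siegel zeros}, arXiv:2610.21099 (2026).

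\bibitem{Lang} S. Lang, \emph{Algebraic Number Theory}, 2nd ed., Springer, 1994.

\bibitem{Lebacque} P. Lebacque, \emph{Generalised Mertens and Brauer--Siegel theorems}, Acta Arith. \textbf{130} (2007), 333--350.

\bibitem{Liu} B. Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835 (2026).

\bibitem{Masser} D. W. Masser, \emph{On polynomials and exponential polynomials in several complex variables}, Invent. Math. \textbf{63} (1981), 81--95.

\bibitem{Neukirch} J. Neukirch, \emph{Algebraic Number Theory}, Springer, 1999.

\bibitem{OAI} OpenAI, \emph{Uniform exclusion of Landau--Siegel zeros}, preprint, 1 October 2026, \url{https://github.com/openai/math}.

\bibitem{Osada} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$}, J. Number Theory \textbf{25} (1987), 230--238.

\bibitem{Siegel} C. L. Siegel, \emph{\"Uber die Classenzahl quadratischer Zahlk\"orper}, Acta Arith. \textbf{1} (1935), 83--86.

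\bibitem{Stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. \textbf{23} (1974), 135--152.

\bibitem{TV} M. A. Tsfasman and S. G. \Vladut, \emph{Infinite global fields and the generalized Brauer--Siegel theorem}, Mosc. Math. J. \textbf{2} (2002), 329--402.

\bibitem{Wong} P.-J. Wong, \emph{On Stark's class number conjecture and the generalised Brauer--Siegel conjecture}, Bull. Aust. Math. Soc. \textbf{106} (2022).

\bibitem{Zykin} A. Zykin, \emph{The Brauer--Siegel and Tsfasman--\Vladut{} theorems for almost normal extensions of number fields}, Mosc. Math. J. \textbf{5} (2005); arXiv:math/0411099.

\end{thebibliography}
\end{document}
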